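\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Hypersurfaces of constant scalar curvature]{Curvature estimates without gradient bounds and the Plateau problem for hypersurfaces of constant scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the curvature of a graph of constant positive scalar curvature over a ball in $\R^n$, $3\le n\le 6$, is bounded in the half ball independently of the height and the gradient of the graph. As an application we solve the Plateau problem for constant scalar curvature in dimensions $3\le n\le5$, with interior smoothness, for boundaries lying on a closed barrier. The solutions are not required to be convex or graphical. The main observation is that the curvature of stable solutions can blow up only along a generalized minimal variety of codimension two.
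\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the regularity and the existence of hypersurfaces $M^n\subset\R^{n+1}$ of constant positive scalar curvature. In terms of the principal curvatures $\kappa=(\lambda_1,\dots,\lambda_n)$ the scalar curvature is $2\sigma_2(\kappa)$, so the equation is
\begin{equation}\label{eq}
\sigma_2(\kappa)=\sum_{i<j}\lambda_i\lambda_j=f,\qquad f>0\ \text{ a constant}.
\end{equation}
The mean curvature $H$ of a solution never vanishes. We choose the normal $\nu$ so that $H>0$, and then \eqref{eq} is elliptic.

The first motivation is the interior regularity problem. For $n=2$ the interior estimate is due to Heinz \cite{H59}. For the Hessian equation $\sigma_2(D^2u)=1$ it was proved by Warren--Yuan \cite{WY} for $n=3$, by Shankar--Yuan \cite{SY} for $n=4$, and by Li--Wu \cite{LW} for all $n$. For graphs of prescribed scalar curvature it was proved by Guan--Qiu \cite{GQ} under a convexity condition, and by Qiu \cite{Q} for $n=3$. Fan--Shankar \cite{FS} treated $n=4$, and Qiu--Yan \cite{QY} recently obtained the estimate for constant scalar curvature in all dimensions.

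All these curvature bounds depend on the $C^1$ norm of the graph or, through the gradient estimate of Korevaar \cite{K}, on its height. Minimal graphs of low dimension satisfy a much stronger estimate, in which the solution does not appear on the right hand side at all. This is the theorem of Heinz \cite{H52}, Schoen--Simon--Yau \cite{SSY} and Simon \cite{Si}. Such an estimate survives when the graphs become vertical, and therefore it gives information on hypersurfaces which are not graphs. We prove an estimate of this kind for the fully nonlinear equation \eqref{eq}.

\begin{thm}\label{main}
Let $3\le n\le 6$. Suppose that the graph of $u\in C^\infty(B_r)$, $B_r\subset\R^n$, satisfies \eqref{eq}. Then
\[
\sup_{B_{r/2}}|\kappa|\le \frac{C}{r},
\]
where $C$ depends only on $n$ and $fr^2$.
\end{thm}

\begin{rem*}
The hypotheses do not bound the gradient. If $fr^2<1$, tilted cylinders $S^2\times\R^{n-2}$ give solutions over $B_r$ with arbitrarily large slope.
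\end{rem*}

The second motivation is the Plateau problem, which asks for a solution of \eqref{eq} spanning a given closed submanifold of codimension two. For constant Gauss curvature it was solved, in the presence of a barrier, by Guan--Spruck \cite{GS} and Trudinger--Wang \cite{TW}. The extensions to other curvature functions, see \cite{SUW,Sm}, concern locally convex hypersurfaces. For $n\ge3$ equation \eqref{eq} does not imply convexity, and the existence results without convexity that we know of are for vertical or radial graphs \cite{ILT,Cr}. Theorem \ref{main} allows us to remove this restriction.

\begin{thm}\label{plateau}
Let $3\le n\le5$ and $f>0$. Let $D\subset\R^{n+1}$ be a bounded smooth domain whose boundary satisfies $H>0$ and $\sigma_2>f$. Let $\Gamma$ be a smooth closed hypersurface of $\partial D$ which divides $\partial D$ into two open sets $S^+$, $S^-$ with common boundary $\Gamma$. Then there is a smooth, properly embedded, stable hypersurface $M\subset D$ of finite area which satisfies \eqref{eq}, separates $S^+$ from $S^-$, and has $\overline M=M\cup\Gamma$.
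\end{thm}

For example, in these dimensions every closed embedded hypersurface of the unit sphere $S^n$ spans an embedded hypersurface of constant scalar curvature $R$, for every $0<R<n(n-1)$.

Stability refers to the functional $\int H-2f\,\mathrm{Vol}$, whose Euler--Lagrange equation is \eqref{eq}; see Definition \ref{def:stable}. Both theorems rest on the following result. The \emph{blow-up set} of a sequence $M_k$ in an open set $U$ consists of the points $Y\in U$ such that $\limsup_k\sup_{M_k\cap O}H=\infty$ for every neighborhood $O$ of $Y$.

\begin{thm}\label{blow}
Let $3\le n\le6$. Let $M_k$ be properly immersed stable solutions of \eqref{eq} in $U\subset\R^{n+1}$, with the same $f$ and with locally uniformly bounded area. Then their blow-up set is an $(n-1,0)$ set.
\end{thm}

The notion of an $(n-1,0)$ set is due to White \cite{W}. It means a closed set that obeys the maximum principle of an $(n-1)$-dimensional minimal submanifold without boundary; see Definition \ref{def:white}. Theorem \ref{blow} is a higher dimensional counterpart of Labourie's theorem \cite{L} that surfaces of positive extrinsic curvature degenerate along geodesics. The blow-up set need not be empty, as one sees from the products of thin spindles of constant Gauss curvature with $\R^{n-2}$.

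Let us describe the ideas and their sources. The integral method of \cite{WY,Q} uses a Jacobi inequality for $\log H$, which fails for $n\ge5$. It does hold where one principal curvature dominates the others, and this is where the equation degenerates. Elsewhere the equation is uniformly elliptic, and the stability argument of \cite{SSY} works for $n\le6$. A single integral inequality covers both regions if the cutoff function is subharmonic on all $(n-1)$-planes. An iteration based on Serre's determinant inequality \cite{Se} then gives Theorem \ref{blow}.

For Theorem \ref{main} we must show that the blow-up set of a sequence of graphs is empty. We prove a sheeting lemma, modeled on the tilt inequality of Schoen--Simon \cite{SS} and on its De Giorgi iteration by Bellettini \cite{Be}. It shows that near a generic blow-up point the solutions are swept out by almost convex plane curves. The blow-up set then lies on the edge of a Lipschitz piece of the limit, and a two-point maximum principle excludes this. The last step is close in spirit to the propagation arguments of \cite{GQ,LW,QY}. The relevance of minimal surfaces to singularities of the $\sigma_2$ equation was pointed out by Mooney \cite{Mo}. Finally, Theorem \ref{plateau} is obtained by letting graphs of dimension $n+1$ become vertical, as was done for Jang's equation by Schoen--Yau \cite{ScY} and Eichmair \cite{E}.

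The constant in Theorem \ref{main} comes from a compactness argument. We do not know the optimal range of dimensions. We do not treat variable $f$, or the regularity of $M$ along $\Gamma$ in Theorem \ref{plateau}.

\section{Preliminary Lemmas}

Throughout, $n\ge3$. Balls in $\R^n$ are written $B_r$, and balls in $\R^{n+1}$ are written $\B_r$. A linear subspace is identified with the orthogonal projection onto it. Integrals over $M$ are taken with respect to area.

Our conventions are $X_{ij}=-h_{ij}\nu$, $\nu_i=h_{ij}e_j$, $A=(h_{ij})$ and $\lambda_1\ge\dots\ge\lambda_n$. For a graph we may assume that $\nu=(Du,-1)/\sqrt{1+|Du|^2}$, and then we call $u$ an admissible solution. The Newton tensor $T=HI-A$ is divergence free. We put
\[
L\phi=\dv(T\nabla\phi),\qquad \langle\xi,\zeta\rangle_T=T(\xi,\zeta),\qquad V=\tr(TA^2).
\]
Since $f$ is constant,
\begin{equation}\label{basic}
H^2=|A|^2+2f,\qquad LX=-2f\nu,\qquad L\nu=-V\nu .
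\end{equation}
The degeneracy of the equation is measured by the ratio $m/H$, where
\[
m^2:=H^2-\lambda_1^2=2f+\lambda_2^2+\dots+\lambda_n^2 .
\]

\begin{lem}\label{alg}
For a solution of \eqref{eq} we have $\sqrt{2f}\le m\le H$ and, in a principal frame,
\begin{equation}\label{ell}
\frac fH\le\frac{m^2}{2H}\le T^{11}\le\frac{m^2}{H},\qquad \frac H4\le T^{jj}\le2H\quad(j\ge2),\qquad cHm^2\le V\le CHm^2 .
\end{equation}
If $\Pi$ is a subspace of the tangent space and $\dim\Pi\ge n-2$, then
\begin{equation}\label{third}
\tr(\Pi ATA)\ge c_0V-CfH .
\end{equation}
The constants $c,c_0,C>0$ depend only on $n$.
\end{lem}

\begin{proof}
We have $T^{11}=m^2/(H+\lambda_1)$, $H/n\le\lambda_1\le H$, and $-H\le\lambda_j\le H/\sqrt2$ for $j\ge2$. This gives \eqref{ell}.

Let $|\lambda_p|\ge|\lambda_q|$ be the two largest among $|\lambda_2|,\dots,|\lambda_n|$. The left side of \eqref{third} is at least the third largest eigenvalue of $ATA$. Looking at the indices $1,p,q$, we see that it is at least $cH\lambda_q^2$. By the equation, $|\lambda_1\lambda_p|\le f+CH|\lambda_q|$. Hence $m^2\le C(\lambda_q^2+f)$, and \eqref{third} follows.
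\end{proof}

\begin{defn}\label{def:stable}
A solution $M$ is \emph{stable} if $\int_M V\phi^2\le\int_M|\nabla\phi|_T^2$ for all compactly supported Lipschitz functions $\phi$.
\end{defn}

Fix a unit vector $E$, and let $z=\langle X,E\rangle$ and $w=-\langle\nu,E\rangle$. Then
\begin{equation}\label{height}
T\nabla z=H\nabla z+\nabla w,\qquad Lz=2fw,\qquad \Delta z=Hw .
\end{equation}
Let $\Phi$ be an ambient function whose restriction to $M$ has compact support. We have $\langle\nabla z,\nabla\Phi\rangle=\Phi_E+w\Phi_\nu$ and $\Delta\Phi=\tr_MD^2\Phi-H\Phi_\nu$. Testing $Lz=2fw$ with $\Phi$ therefore gives
\begin{equation}\label{ident}
\int_MH\,\Phi_E=\int_Mw\,\big(\tr_MD^2\Phi-2H\Phi_\nu-2f\Phi\big).
\end{equation}

\begin{lem}\label{mass}
The graph $M$ of an admissible solution over $B_{2r}(x_0)$ is stable. For every $X_0=(x_0,z_0)$ it satisfies
\[
|M\cap\B_r(X_0)|\le C(n)r^n,\qquad\int_{M\cap\B_r(X_0)}H\le C(n)r^{n-1}.
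\]
\end{lem}

\begin{proof}
Take $E$ vertical. Then $w>0$ and $Lw+Vw=0$, which implies stability.

Extend $\nu$ by vertical translation, so that $\dv\nu=H>0$. If $O$ is a bounded piecewise smooth region below the graph, the divergence theorem gives
\begin{equation}\label{outward}
|\partial O\cap M|\le|\partial O\setminus M| .
\end{equation}
This proves the area bound.

In the same way $\int_{B_{3r/2}(x_0)}H\,dx\le Cr^{n-1}$, and in particular $f\le Cr^{-2}$. Use \eqref{ident} with $\Phi=\phi(x)\chi(z)$. Here $\phi$ is a standard cutoff between $B_r(x_0)$ and $B_{3r/2}(x_0)$, and $\chi$ satisfies $0\le\chi'\le1$, $\chi'=1$ on $[z_0-r,z_0+r]$, $|\chi|\le2r$ and $|\chi''|\le C/r$. Since $w\,dM=dx$, the right side of \eqref{ident} is at most $C\int_{B_{3r/2}(x_0)}(r^{-1}+H)\,dx\le Cr^{n-1}$.
\end{proof}

Serre \cite{Se} proved that a smooth compactly supported field $S$ of nonnegative symmetric matrices on $\R^n$ satisfies
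\[
\int(\det S)^{\frac1{n-1}}\le C(n)\Big(\int|\dv S|\Big)^{\frac n{n-1}} .
\]
We need this inequality on a hypersurface.

\begin{lem}\label{sob}
Let $S\ge0$ be a compactly supported Lipschitz symmetric $2$-tensor on an immersed hypersurface $M$. Then
\[
\int_M(\det S)^{\frac1{n-1}}\le C(n)\Big(\int_M|\dv S|+|\tr(SA)|\Big)^{\frac n{n-1}} .
\]
\end{lem}

\begin{proof}
Let $\pi$ be the projection onto $E^\perp$. The push-forward of $\pi S\pi^t\,dM$ is a nonnegative matrix valued measure on $E^\perp$. Its divergence is the push-forward of $\pi(\dv S-\tr(SA)\nu)\,dM$. Its absolutely continuous part has density $\sum\pi S\pi^t/|w|$, where the sum is over the preimages. By mollification and Fatou's lemma, Serre's inequality applies to this density. Since $\det^{1/(n-1)}$ is superadditive, we obtain the required bound for $\int_M(|w|\det S)^{1/(n-1)}$. Now sum over an orthonormal basis of vectors $E$.
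\end{proof}

\begin{defn}[\cite{W}]\label{def:white}
A relatively closed subset $Z$ of an open set in $\R^{n+1}$ is an \emph{$(n-1,0)$ set} if the following holds. Whenever $\phi\in C^2$ and $\phi|_Z$ has a local maximum at $Y$, there is an $(n-1)$-plane $P$ with $\tr_PD^2\phi(Y)\le0$.
\end{defn}

Applying the definition to $e^{N\phi}$ and letting $N\to\infty$, we see that $P$ can be taken orthogonal to $D\phi(Y)$.

\begin{lem}\label{positive}
A nonempty $(n-1,0)$ set $Z$ satisfies $\mathcal H^{n-1}(Z)>0$.
\end{lem}

\begin{proof}
Let $Z_0$ be a compact neighborhood in $Z$ of a point $Y_0\in Z$. Consider the convex function
\[
F(a)=\max_{Y\in Z_0}\big(a\cdot Y-\tfrac12|Y|^2\big).
\]
Let $a$ be a point near $Y_0$ at which $F$ is twice differentiable. Then $Y=DF(a)$ is the point of $Z$ nearest to $a$. Put $S=D^2F(a)+\eps I$. For $Y'\in Z_0$ and small $h$,
\[
(a+h)\cdot Y'-\tfrac12|Y'|^2\le F(a)+h\cdot Y+\tfrac12Sh\cdot h .
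\]
Choosing $h=S^{-1}(Y'-Y)$, we find a quadratic function of $Y'$ with Hessian $S^{-1}-I$ whose restriction to $Z$ has a local maximum at $Y$.

If $D^2F(a)$ had rank at most $n-2$, every $(n-1)$-plane $P$ would meet its kernel nontrivially. Then $\tr_P(S^{-1}-I)\ge\eps^{-1}-(n-1)>0$ for small $\eps$, which is excluded. So near $Y_0$ the map $DF$ takes values in $Z$ and has rank at least $n-1$ almost everywhere. It is Lipschitz on each of countably many sets which cover almost all points. Fubini's theorem and the area formula on $(n-1)$-planes now give the result.
\end{proof}

\section{A differential inequality for the mean curvature}

Set $b=\log H$ and $Q=(|\nabla A|^2-|\nabla H|^2)/H$.

\begin{lem}\label{kato}
For a solution of \eqref{eq} we have
\begin{equation}\label{jacobi}
Lb\ge Q-|\nabla b|_T^2-V .
\end{equation}
Moreover,
\begin{equation}\label{k1}
Q\ge\frac4n|\nabla b|_T^2\quad\text{everywhere},\qquad Q\ge\frac43|\nabla b|_T^2\quad\text{where }m\le\frac H4,
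\end{equation}
and almost everywhere
\begin{equation}\label{k2}
H\,|\nabla(m/H)|^2\le Q .
\end{equation}
\end{lem}

\begin{proof}
The computation behind \eqref{k1} is of the same type as those in \cite{Q,SY}. Since the constants matter here, it is carried out in the appendix.
\end{proof}

\section{A local estimate for stable hypersurfaces}

The following estimate is of Pogorelov type, but it needs no control of the normal.

\begin{thm}\label{local}
Let $3\le n\le6$, and let $M$ be an immersed stable solution of \eqref{eq}. Let $\phi\in C^2(M)$ be such that $\{\phi\ge0\}$ is compact and has area at most $K$. Suppose that
\[
\phi\le K,\qquad|\nabla\phi|\le K,\qquad L\phi\ge-Km\qquad\text{on }\{\phi>0\}.
\]
Then $H\le C(n,f,K,\delta)$ on $\{\phi>\delta\}$, for every $\delta>0$.
\end{thm}

\begin{proof}
We integrate over $\{\phi>0\}$. Put
\[
\psi=H^{7/4}\phi^{32},\qquad\xi=\nabla b,\qquad\zeta=32\nabla\log\phi,
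\]
so that $\nabla\psi=\psi(\frac74\xi+\zeta)$. Test \eqref{jacobi} with $\psi^2$, test $L\phi\ge-Km$ with $32\psi^2/\phi$, and use $\psi$ in the stability inequality. We obtain
\begin{align}
\int\psi^2\Big(Q+\frac52|\xi|_T^2+2\langle\xi,\zeta\rangle_T\Big)&\le\int\psi^2V,\label{i1}\\
\int\psi^2\Big(\frac{63}{32}|\zeta|_T^2+\frac72\langle\xi,\zeta\rangle_T\Big)&\le C\int\psi^2\frac m\phi,\label{i2}\\
\int\psi^2V&\le\int\psi^2\Big|\frac74\xi+\zeta\Big|_T^2.\label{i3}
\end{align}
Add \eqref{i1}, \eqref{i3} and $\frac47$ times \eqref{i2}. The result is $\int\psi^2F\le C\int\psi^2m/\phi$, where
\[
F=Q-\frac9{16}|\xi|_T^2+\frac12\langle\xi,\zeta\rangle_T+\frac18|\zeta|_T^2 .
\]

Where $m\le H/4$, we use $|\xi|_T^2\le\frac34Q$ and $\frac12|\langle\xi,\zeta\rangle_T|\le\frac58|\xi|_T^2+\frac1{10}|\zeta|_T^2$. This gives
\[
F\ge\frac7{64}Q+\frac1{40}|\zeta|_T^2 .
\]
Where $m>H/4$, we use $|\xi|_T^2\le\frac32Q$, which holds because $n\le6$, and $\frac12|\langle\xi,\zeta\rangle_T|\le\frac1{16}|\xi|_T^2+|\zeta|_T^2$. In this region
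\[
F\ge\frac1{16}Q-|\zeta|_T^2,\qquad|\zeta|_T^2\le\frac{CH}{\phi^2}\le\frac{Cm}{\phi^2}.
\]
In both cases $F\ge c(Q+|\zeta|_T^2)-Cm\phi^{-2}$. Using \eqref{i3} once more, we get
\[
\int\psi^2V\le C\int\psi^2\frac m{\phi^2}.
\]
Since $V\ge cHm^2\ge c\sqrt f\,Hm$, the part of the right side where $H\phi^2$ is large can be absorbed. On the remaining part the integrand is at most $H^{9/2}\phi^{62}\le C$. Hence
\begin{equation}\label{start}
\int m^2H^{9/2}\phi^{64}\le C .
\end{equation}

In the appendix we show by iteration that a bound for $\int_{\{\phi>\delta/2\}}m^2H^{a+1}$ with $a=7/2$ implies a bound for $H$ on $\{\phi>\delta\}$. The iteration requires $a>(n-1)(n-2)/n$, and this holds for $n\le6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blow}]
Let $Z$ be the blow-up set. Suppose that $\phi_0|_Z$ has a local maximum at $Y$, with $\phi_0(Y)=0$, and that $\tr_PD^2\phi_0(Y)>0$ for every $(n-1)$-plane $P$. On a small ball $\B_{2\rho}(Y)$ let
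\[
\phi=\phi_0-|X-Y|^4+\rho^4/2-\chi .
\]
Here $\chi\ge0$ is smooth, vanishes on $\B_\rho(Y)$, and is so large near $\partial\B_{2\rho}(Y)$ that $\phi<0$ there.

The compact set $\{\phi\ge0\}\setminus\B_\rho(Y)$ misses $Z$. So the curvature of $M_k$ is uniformly bounded on it, and $L\phi\ge-C\ge-C'm$ there. In $\B_\rho(Y)$ we have $\tr_PD^2\phi\ge0$ for all $P$. By the definition of $m$ and \eqref{ell}, $T$ differs by at most $Cm$ from $H$ times the projection onto $\mathrm{span}(e_2,\dots,e_n)$. Hence
\[
L\phi=\tr(TD^2\phi)-2f\phi_\nu\ge-Cm
\]
in $\B_\rho(Y)$ as well. Theorem \ref{local} bounds the curvature of $M_k$ near $Y$, contradicting $Y\in Z$.
\end{proof}

\section{Lipschitz graphs}

We show that an $(n-1,0)$ set cannot lie on a Lipschitz limit of solutions. It is important for later use that the equation is needed on one side of the set only.

\begin{lem}\label{face}
Let $u$ be a Lipschitz function on $\R^n$, and let $Z$ be its graph over a compact set $Z'$. Let $y_0\notin Z'$, let $y_1$ be a point of $Z'$ nearest to $y_0$, and put $\xi=(y_1-y_0)/|y_1-y_0|$. The following two conditions cannot both hold.
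\begin{enumerate}
\item $Z$ is an $(n-1,0)$ set in a neighborhood of $(y_1,u(y_1))$.
\item For some $\rho>0$ and $f>0$, on the set
\[
\{y+te:\ y\in Z'\cap B_\rho(y_1),\ 0<t<\rho,\ |e|=1,\ |e-\xi|<\rho\}
\]
$u$ is a locally uniform limit of admissible solutions $u_k$ of \eqref{eq} with uniformly bounded gradients.
\end{enumerate}
\end{lem}

\begin{proof}
Assume both. We may take $\rho<1/10$ so small that (1) holds over $B_\rho(y_1)$. Moving $y_0$ towards $y_1$, we may assume that the nearest point is unique. Let $\ell$ bound all the Lipschitz constants. Fix $R\ge4\ell$ so large that $\xi\cdot e\ge1-2\ell/R$ implies $|e-\xi|<\rho$ for unit vectors $e$. Put
\[
s(y)=|y-y_0|-|y_1-y_0|,\qquad K(y)=1+\frac1j\log\big(1+Ns(y)\big),
\]
\[
\psi(h,y)=R\big(\delta^{-\eps}K(y)|h|^{1+\eps}-\xi\cdot h\big).
\]
We shall choose $j$ large, $N$ large, $\eps$ small and $\delta$ small, in this order. The constants $c,C$ below do not depend on these parameters.

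\emph{Step 1.} Maximize $u(y+h)-u(y)-\psi(h,y)$ over $y\in Z'$ and $h=te\in\R^n$, where $t\ge0$ and $|e|=1$. This function lies between the two expressions
\[
(R\,\xi\cdot e\pm\ell)\,t-R\delta^{-\eps}K(y)t^{1+\eps}.
\]
For $p,q>0$ the maximum in $t$ of $pt-qt^{1+\eps}$ is $C_\eps(p^{1+\eps}/q)^{1/\eps}$. Comparing with $y=y_1$ and $e=\xi$, we see that the maximum is positive, and that at every maximum point
\[
(R\,\xi\cdot e+\ell)^{1+\eps}\ge K(y)(R-\ell)^{1+\eps}.
\]
Since $K\ge1$ on $Z'$, it follows that
\begin{equation}\label{loc}
|e-\xi|<\rho,\qquad K(y)<3,\qquad0<(t/\delta)^\eps<2 .
\end{equation}
In particular $s(y)\le e^{2j}/N$. So $y$ is close to $y_1$ when $N$ is large, and $t$ is as small as we like when $\delta$ is small.

By (2), for large $k$ the function $u_k(y+h)-u(y)-\psi(h,y)$ has a local maximum at a point $(h,y)$ that satisfies \eqref{loc}. We compute at this point. Write $p=Du_k(y+h)$ and $S=D^2u_k(y+h)$. Then $p=\psi_h$ and $S\le\psi_{hh}$. The first relation gives $(t/\delta)^\eps\ge1/8$.

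Let $\omega=Ds(y)$ and $\gamma=N/(j(1+Ns))$. Then $Ne^{-2j}/j\le\gamma\le N$, and
\[
DK=\gamma\omega,\qquad D^2K=-j\gamma^2\omega\otimes\omega+\gamma D^2s .
\]
For $|v|\le1$ we therefore have
\begin{gather*}
|\psi_{hh}|\le C/t,\qquad\psi_{hh}(e,e)\le C\eps/t,\qquad|\psi_y\cdot v|+t|\psi_{hy}v|\le Ct\gamma|\omega\cdot v|,\\
\psi_{yy}(v,v)\le-cjt\gamma^2(\omega\cdot v)^2+Ct\gamma .
\end{gather*}
Because $|A|\le H$, the upper bound for $S$ also gives $|S|\le C/t$.

\emph{Step 2.} Let $\alpha>0$ be a small constant, and put $h'=h+\alpha tS(y'-y)$. The function
\[
\Psi(y',z')=u_k(y'+h')-z'-\psi(h',y')
\]
has a local maximum on $Z$ at $(y,u(y))$. Its gradient there is $(p-\psi_y,-1)$. Its second derivative in a direction with horizontal part $v$ is
\[
S(v,v)+2\alpha t|Sv|^2+\alpha^2t^2(S-\psi_{hh})(Sv,Sv)-2\alpha t\,Sv\cdot\psi_{hy}v-\psi_{yy}(v,v).
\]
We fix $\alpha$ so that the third term is at least $-\alpha t|Sv|^2$.

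By (1) there are $n-1$ orthonormal vectors $(v_i,(p-\psi_y)\cdot v_i)$ for which these second derivatives have nonpositive sum. Put
\[
a^2=\sum|Sv_i|^2,\qquad d^2=\gamma^2\sum(\omega\cdot v_i)^2 .
\]
The vectors $(v_i,p\cdot v_i)$ are tangent to the graph of $u_k$, and their Gram matrix is $I+O(td)$. The trace of $A$ on a tangent $(n-1)$-plane is at least $T^{11}\ge f/H$. Hence $\sum S(v_i,v_i)\ge f/H-Ctad$, and we arrive at
\[
\frac f{tH}+\alpha a^2+cjd^2\le Cad+C\gamma .
\]
We fix $j$ so large that $Cad$ is absorbed. Then
\begin{equation}\label{conc}
f\le C\gamma tH,\qquad|Sv_i|\le C\gamma^{1/2},\qquad|\omega\cdot v_i|\le C\gamma^{-1/2}.
\end{equation}

Next we fix $N$ so large that $\omega\cdot e\ge1/2$ and that, by the last inequality, $v_1,\dots,v_{n-1},e$ is a uniformly nondegenerate basis of $\R^n$. From $S(e,e)\le C\eps/t$ and \eqref{conc} we get $H\le C(\eps/t+N^{1/2})$. Thus
\[
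f\le CN(\eps+tN^{1/2}).
\]
This is false if $\eps$, and then $\delta$, are small enough.
\end{proof}

The next lemma is the estimate of Qiu--Yan \cite{QY}, who proved it in all dimensions. It is stated there for one normalization of the radius. We need arbitrarily small balls, so we include a proof in our range of dimensions.

\begin{lem}\label{lip}
Let $3\le n\le6$. An admissible solution on $B_r$ with $|Du|\le\ell$ satisfies $H(0)\le C(n,f,r,\ell)$.
\end{lem}

\begin{proof}
Otherwise there are such solutions $u_k$, converging uniformly to a function $u$, whose blow-up set $Z$ is not empty. By Theorem \ref{blow}, $Z$ is an $(n-1,0)$ set contained in the graph of $u$. If some point of $B_{r/4}$ is not in the projection of $Z$, Lemma \ref{face} gives a contradiction. So $Z$ contains the graph of $u$ over $B=B_{r/4}$.

Let $K$ be large. Let $\mathcal C_k$ be the set of points which minimize $u_k+\frac K2|x-a|^2$ over $\overline B$ for some $a\in\overline B_{r/8}$. These points are interior, and $x+Du_k/K$ maps $\mathcal C_k$ onto $\overline B_{r/8}$. On $\mathcal C_k$ we have $\lambda_n\ge-K$, so the equation gives $\lambda_1\lambda_2\le f+CKH$, and thus $\lambda_2\le CK$. Therefore
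\[
|B_{r/8}|\le\int_{\mathcal C_k}\det(I+D^2u_k/K)\,dx\le C|\mathcal C_k|+\frac CK\int_BH\,dx .
\]
For a fixed large $K$ we get $|\mathcal C_k|\ge c$. So the corresponding contact set $\mathcal C$ of $u$ has positive measure. The supremum $\underline u$ of the touching paraboloids is semiconvex, satisfies $\underline u\le u$, and equals $u$ on $\mathcal C$.

Since $\int_B|D^2u_k|\le C\int_BH\le C$, the gradient $Du$ has bounded variation. Hence at almost every point $u$ has a second order Taylor polynomial in the $L^1$ sense, and $\underline u$ has one in the pointwise sense \cite[Chapter 6]{EG}. At almost every $x_0\in\mathcal C$ the two polynomials coincide. Call this polynomial $q$. Then $u\ge q-o(|x-x_0|^2)$.

As $u$ has nonnegative mean curvature in the weak sense, $\dv(\mathsf a\,D(u-q))\ge-C$ for a uniformly elliptic matrix $\mathsf a$. The local maximum principle \cite[Chapter 8]{GT}, applied on balls of radius $\tau\rho$, gives
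\[
\sup_{B_\rho(x_0)}(u-q)\le\tau^{-n}o(\rho^2)+C\tau^2\rho^2\qquad\text{for every }\tau\in(0,1).
\]
Thus $u=q+o(|x-x_0|^2)$.

Touching $u_k$ from above by $q+\eps|x-x_0|^2$ plus a constant, we find that the graph of $q$ has $H>0$ and $\sigma_2\ge f$ at $x_0$. So its second fundamental form has positive trace on every tangent $(n-1)$-plane. But $q(x)-\eps|x-x_0|^2-z$ has a local maximum on $Z$ at $(x_0,u(x_0))$. For small $\eps$ this contradicts Definition \ref{def:white}.
\end{proof}

\section{Sheeting lemmas}

We call a continuous function $g$ on $M$ a \emph{tilt function} if it is locally $C^{1,1}$ on $\{g>0\}$, and if at each point it equals one of finitely many functions $|R\nu|$, where $R$ is a fixed subspace of dimension at least $n-1$. The constant $1$ is an example.

\begin{lem}\label{sheet}
Let $M$ be an immersed stable solution with $f\le1$, let $g$ be a tilt function, and let $0<t\le c_0/4$. Let $\chi$ be a function with $|\nabla\chi|\le K$ such that $\{\chi\ge0,\ g\ge t\}$ is compact in the interior of $M$. There is $\eps=\eps(n,t,K)>0$ such that
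\[
\int_{\{\chi>0,\ g>t\}}(1+H)\le\eps\qquad\text{implies}\qquad g\le2t\ \text{ on }\{\chi>1\}.
\]
\end{lem}

\begin{proof}
At almost every point of $\{g>0\}$, $g$ agrees to second order with some $|R\nu|$. By \eqref{basic},
\[
g\,(Lg+Vg)=\tr(\Pi ATA)\ge0,\qquad\Pi=R\cap\nu^\perp .
\]
Since $g\le1$, \eqref{third} gives $Lg+Vg\ge c_0V-CH$. We also have $|\nabla g|\le H$ and $|T\nabla g|\le\sqrt{2HV}$.

For $t\le s\le2t$, insert $(g-s)_+\eta$ in the stability inequality and integrate by parts. We get
\[
\int(g-s)_+\eta^2\big(Lg+Vg-sV\big)\le\int(g-s)_+^2|\nabla\eta|_T^2 .
\]
As $s\le c_0/2$, this yields
\begin{equation}\label{cacc}
\int(g-s)_+\eta^2V\le C\int_{\{g>s\}}H(\eta^2+|\nabla\eta|^2).
\end{equation}

Let $E_i=\{g>(2-2^{-i})t,\ \chi>1-2^{-i}\}$ and $Y_i=\int_{E_i}(1+H)$. Let $\psi$ be a product of piecewise linear cutoffs in $g$ and in $\chi$, which equals $1$ on $E_{i+1}$ and vanishes from the levels halfway between those of $E_{i+1}$ and $E_i$ on. By \eqref{cacc}, $\int_{\{\psi>0\}}V\le C^{i+1}Y_i$.

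Apply Lemma \ref{sob} to $S=\psi(T+I)$. We have $\det(T+I)\ge c(1+H)^{n-1}$, and
\[
|\dv S|+|\tr(SA)|\le C^{i+1}(1+H+V)\qquad\text{on }\{\psi>0\}.
\]
Hence $Y_{i+1}\le C^{i+1}Y_i^{n/(n-1)}$. If $Y_0$ is small, then $Y_i\to0$, and the lemma follows.
\end{proof}

Let $\G(\eps)$ be the class of hypersurfaces which, after a rotation, are graphs of admissible solutions with $0<f\le\eps$ over a domain containing $B_{100}$. The class is preserved if we move a point of $\B_{20}$ to the origin and dilate by a factor at least $2$.

\begin{lem}\label{flat}
\textup{(a)} Let $M_j\in\G(1)$, let $U\subset\B_{20}$ be open, and suppose $\int_{M_j\cap U}H\to0$. Then a subsequence converges in $U$ to a properly embedded totally geodesic hypersurface $\Sigma$, possibly empty. Locally, $M_j$ is a union of a bounded number of graphs which converge to $\Sigma$ in $C^1$.

\textup{(b)} For every $\eta>0$ there is $\eps>0$ with the following property. Suppose $M\in\G(1)$, $X_0\in\B_{10}$, $r\le1/2$ and $\int_{M\cap\B_r(X_0)}H\le\eps r^{n-1}$. Then every $X\in M\cap\B_{r/2}(X_0)$ is the center of a piece of $M$ which is a graph of slope at most $\eta$ over the disc of radius $r/4$ in $T_XM$.
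\end{lem}

\begin{proof}
Part (b) follows from (a) by scaling and contradiction. To prove (a), pass to a limit $\mu$ of the area measures, regarded as measures in the variables $(X,\nu)$. For a smooth function $\beta$ and a fixed vector $v$, the tangent field $\beta(\nu)v^\top$ has divergence $O(H)$. Hence
\[
\int\beta(\nu)\,\big\langle v-\langle v,\nu\rangle\nu,\ D\Phi\big\rangle\,d\mu=0\qquad\text{for all }\Phi\in C_c^\infty(U).
\]
Disintegrating with respect to $\nu$, we see that in each ball contained in $U$, $\mu$ is a superposition of hyperplanes with their normals.

Let $\Sigma$ be the support of the limit area measure. Lemma \ref{sheet} with $g=1$ shows that $M_j\to\Sigma$ locally in the Hausdorff sense. It also shows that the limit measure has a uniform positive lower $n$-density on $\Sigma$. So $\Sigma$ has locally finite $\mathcal H^n$ measure, and it is locally a finite union of hyperplanes. Near a point lying on only one hyperplane $\Pi$, Lemma \ref{sheet} with $g=|\Pi\nu|$ gives the $C^1$ convergence.

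It remains to exclude intersections. If two of the hyperplanes meet in $U$, they do so along an $(n-1)$-plane $P$. Choose a point of $P$ near which all the hyperplanes of $\Sigma$ contain $P$. Near this point, slice $M_j$ by small two-dimensional discs orthogonal to $P$ and centered on $P$. By the coarea formula, the integral over $P$ of the total absolute curvature of the slices is at most $\int|A|$, which tends to $0$. So we can choose smooth slices whose total absolute curvature tends to $0$. By the $C^1$ convergence away from $P$, each of these slices contains two arcs which converge in $C^1$ to two different diameters of the disc. The arcs must cross, which is impossible since $M_j$ is embedded.
\end{proof}

The next lemma distinguishes graphs from general stable solutions.

\begin{lem}\label{tube}
There is $\eps=\eps(n)>0$ such that, if $0\in M\in\G(\eps)$, the component of $M\cap\B_1$ through $0$ is not contained in the $\eps$-neighborhood of an $(n-1)$-plane through $0$.
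\end{lem}

\begin{proof}
Suppose that this component $N$ lies in the $\eps$-neighborhood of $P$. Write $X=(x,y)\in P\times P^\perp$. The hypersurface $N$ divides $\B_1$ into two regions, and one of them, $O$, lies in $\{|y|\le\eps\}$. The Hessian of $|y|^2-|x|^2/n$ has positive trace on every hyperplane. So the maximum of this function over $\overline O$ is attained at a point of $N$, and there $N$ has positive mean curvature with respect to the outer normal of $O$. Thus $\nu$ points out of $O$. If $\Omega$ is the closed epigraph, the component $G$ of $\Omega\cap\B_1$ through $0$ is therefore contained in $\{|y|\le\eps\}$.

Let $E$ be the upward vertical vector, $z$ the height, and $X'$ the horizontal part of $X$. As $G$ contains $sE$ for $0\le s<1$, we may assume that $E\in P$, after replacing $\eps$ by $C\eps$. Let $G'$ be the component through $0$ of the compact set $\Omega\cap\{|X'|\le\frac12,\ z\le\frac12\}$. Raising its points to the level $z=\frac12$ maps $G'$ into $G$. Hence $G'\subset\{|y|\le\eps\}$.

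Fix a smooth convex region $W\subset P\cap\{|X'|\le\frac14,\ z\le\frac14\}$ with $0$ in its interior, which is a downward half-cylinder with a rounded cap. By exponentiating and truncating the signed distance, we find a function $\rho$ on $P$ with bounded $C^2$ norm and the following properties. It is positive inside $W$ and negative outside, and for some $c>0$ the set $\{|\rho|\le c\}$ is a thin collar of $\partial W$ on which $\Delta\rho\ge1$. Put
\[
\phi_t=\rho(x-tE)+K|y|^2,\qquad t\le0 .
\]
By interlacing of eigenvalues, we can fix $K=K(n)$ so that, where $|\rho|\le c$, the restriction of $D^2\phi_t$ to any hyperplane has $\sigma_1>0$ and
\[
\sigma_2\ge2K\Delta\rho+\sigma_2(D^2\rho)\ge1 .
\]

Let $K\eps^2<c$. Then $\max_{G'}\phi_t$ is negative for very negative $t$ and positive for $t=0$, so it vanishes for some $t$. At the maximum point $|\rho|\le c$, so this point is away from the top and the sides of $G'$. It is not interior to $\Omega$, and hence it lies on $M$. There $D\phi_t=s\nu$ with $0\le s\le C(n)$, and $sA\ge D^2\phi_t|_{TM}$. Thus $s^2f\ge1$, which is false for small $\eps$.
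\end{proof}

Let $P$ be an $(n-1)$-plane and write $X=(x,y)\in P\times P^\perp$, with $y=(y_1,y_2)$. Suppose that $|P\nu|\le\eps\le1/2$. Then the \emph{slices} $M\cap\{x=\mathrm{const}\}$ are smooth plane curves. We define their angle $\theta$ and their unit tangent $\tau$ by
\[
P^\perp\nu=|P^\perp\nu|\,(\sin\theta,-\cos\theta),\qquad\tau=(\cos\theta,\sin\theta).
\]
The angle is lifted continuously to $\R$ on simply connected sets. Along a slice $d\theta/ds=A(\tau,\tau)/|P^\perp\nu|$, so the coarea formula gives
\begin{equation}\label{coarea}
d\theta\,dx=A(\tau,\tau)\,dM=\big(H-T(\tau,\tau)\big)\,dM .
\end{equation}
We can \emph{transport} an arc from the slice over $x_0$ to the slice over $x$, by lifting the segment from $x_0$ to $x$ to $M$ orthogonally to the slices. This changes $y$ by at most $2\eps|x-x_0|$.

\begin{lem}\label{convex}
For every $\eta\in(0,1)$ there is $\eps>0$ with the following property. Suppose $M\in\G(\eps)$ and $|P\nu|\le\eps$ on $M\cap\B_{10}$. If a simple arc of a slice lies in $\B_1$ and runs from $p$ to $q$ in the direction $\tau$, then $\theta(q)\ge\theta(p)-\eta$.
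\end{lem}

\begin{proof}
Suppose that $M_j$ and arcs $\gamma_j$ from $p_j$ to $q_j$ are counterexamples with $\eps_j\to0$. After a rigid motion and a dilation, $P$ is fixed, $p_j=0$, and $\gamma_j$ has diameter $4$. Let $H\,dM_j\to\sigma$. We work in $\{|x|<1,\ |y|<9\}$.

By \eqref{ident} with $E\in P$, the limit is a product $\sigma=dx\times\sigma'$. For $E\in P$, \eqref{height} and an integration by parts also give $\int\Phi|\nabla z|_T^2=\int\Phi H+o(1)$. We sum this over a basis of $P$ and use $\tr T=(n-1)H$. It follows that $\int\Phi\tr(TP^\perp)\to0$, and so
\begin{equation}\label{small}
\int T(\tau,\tau)\to0\qquad\text{on compact sets}.
\end{equation}

Choose $b_j\in\gamma_j$ converging to a point which is not an atom of $\sigma'$. Either $\theta(p_j)>\theta(b_j)+\eta/2$ or $\theta(q_j)<\theta(b_j)-\eta/2$. The two cases are symmetric under a reflection of $P^\perp$, and we treat the first. Choose $\rho_0\in(0,1)$ so that the circle $|y|=\rho_0$ contains no atom. Follow the slice backwards from $p_j$ to its first point $a_j$ on this circle.

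Transport the arc from $a_j$ to $b_j$ over the disc $|x|<\delta$. We obtain an immersed strip $S_j$, which covers each point of $M_j$ at most twice. It is stable, since it carries a positive solution of $Lw+Vw=0$. Lemma \ref{flat}(b) applies on small balls about the limits of $a_j$ and $b_j$. So we can fix $\delta$ such that, for large $j$, the angle $\theta$ oscillates by at most $\eta/20$ on each of the two sides of $S_j$.

Call $x$ bad if the negative variation of $\theta$ on the slice of $S_j$ over $x$ exceeds $\eta/20$. By \eqref{coarea} and \eqref{small}, the measure of the bad set tends to $0$. On the other slices $\theta\le\theta(b_j)+\eta/10$. Hence on both sides of $S_j$,
\[
\theta<\theta_j:=\theta(b_j)+\eta/4 .
\]

We claim that $\int_{\{\theta>\theta_j\}}(1+H)\to0$ on $S_j$. The integral of $d\theta$ over $\{\theta>\theta_j\}$ vanishes on every slice. So, by \eqref{coarea} and \eqref{small},
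\[
\int_{\{\theta>\theta_j\}}H=\int_{\{\theta>\theta_j\}}T(\tau,\tau)\to0 .
\]
For the area, cover $S_j$ by balls of radius $\rho/2$ whose doubles have bounded overlap. The hypothesis of Lemma \ref{flat}(b), with slope $1/10$, fails for at most $C\rho^{1-n}$ of the doubles. By Lemma \ref{mass} these contain area at most $C\rho$. In the other balls the slices have length at most $C(\rho)$. Since $\{\theta>\theta_j\}$ lies over the bad set, its area is at most $C\rho+o(1)$. As $\rho$ is arbitrary, the claim follows.

Now define $g\ge0$ on $S_j$ by
\[
g^2=|P\nu|^2+|P^\perp\nu|^2\sin^2\min\big\{(\theta-\theta_j)_+,\ \pi/2\big\}.
\]
This is a tilt function. The three subspaces are $P$, $P\oplus\R(\cos\theta_j,\sin\theta_j)$ and $\R^{n+1}$. For fixed $t>0$ and large $j$ we have $\{g\ge t\}\subset\{\theta>\theta_j\}$. Lemma \ref{sheet}, with $\chi=2-4|x|/\delta$, gives $g(p_j)\to0$. But $g(p_j)\ge\sin(\eta/4)$, a contradiction.
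\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}
By scaling we may take $r=1$. Suppose that the theorem fails. After vertical translations we obtain admissible graphs $M_k$ over $B_1$, with the same $f$, and points of $M_k$ which converge in $B_1\times\R$ and at which $H\to\infty$. By Lemma \ref{mass} we may assume that the measures $dM_k$, $H\,dM_k$ and $T\,dM_k$ converge to $\mu$, $\sigma$ and $S\sigma$. Here $T$ is regarded as an $(n+1)\times(n+1)$ matrix, and $S$ is a bounded field of nonnegative symmetric matrices. By Theorem \ref{blow}, the blow-up set $Z\subset B_1\times\R$ is a nonempty $(n-1,0)$ set.

\emph{Step 1. Choice of a point of $Z$.}
By Lemma \ref{flat}(b) and Lemma \ref{lip}, there is $\eps_0=\eps_0(n)>0$ such that
\begin{equation}\label{density}
\sigma(\overline\B_\rho(Y))\ge\eps_0\rho^{n-1}
\end{equation}
for all $Y\in Z$ and all small $\rho$, locally uniformly in $Y$. Together with Lemma \ref{positive} this gives $\sigma(Z)>0$. Choose a point of $Z$ which is a Lebesgue point, with respect to $\sigma$, of $S$ and of the characteristic function of $Z$. We take it as the origin and put $S_0=S(0)$.

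Along a sequence $r_j\to0$, the measures $r_j^{-n}\mu(r_j\,\cdot)$ and $r_j^{1-n}\sigma(r_j\,\cdot)$ converge to $\mu_\infty$ and $\sigma_\infty\ne0$. From $LX=-2f\nu$ and the area bound we get $\dv(S_0\sigma_\infty)=0$. So $\sigma_\infty$ is invariant under translations in the range $P$ of $S_0$. Since $\sigma_\infty(\B_R)\le CR^{n-1}$ for all $R$, we have $\dim P\le n-1$.

Put $\widetilde M_j=r_j^{-1}M_{k_j}$, where $k_j$ is any sequence growing so fast that the three measures of $\widetilde M_j$ converge to $\mu_\infty$, $\sigma_\infty$ and $S_0\sigma_\infty$. Then $\int\tr(TP^\perp)\to0$ on compact sets. On the other hand, \eqref{ell} gives
\[
\tr(TP^\perp)\ge\frac H4\sum_{i\ge2}|P^\perp e_i|^2\ge\frac H4\big(n-1-\dim P+|P\nu|^2\big).
\]
Therefore $\dim P=n-1$, and on compact sets
\begin{equation}\label{tilt}
\int_{\widetilde M_j}H|P\nu|^2\to0 .
\end{equation}

Write $X=(x,y)\in P\times P^\perp$ and $\sigma_\infty=dx\times\sigma'$. By \eqref{density} and the choice of the origin, the sets $r_j^{-1}Z$ converge to the support of $\sigma_\infty$, and \eqref{density} holds for $\sigma_\infty$ at every point of its support. So $\sigma'$ consists of isolated atoms, one of which is at $0$. After multiplying $r_j$ by a small constant, the support of $\sigma_\infty$ in $\B_{20}$ is $P\cap\B_{20}$.

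\emph{Step 2. The shape of $M_k$ near this point.}
By Lemma \ref{flat}(a), $\widetilde M_j$ converges in $\B_{20}\setminus P$ to an embedded totally geodesic hypersurface $\Sigma$, which is the support of $\mu_\infty$ there. By the area bound, only finitely many of its components come near $0$. After shrinking $r_j$ by another constant factor, all components have $0$ in their closure. Each of them is then either a half-hyperplane bounded by $P$, or the complement of $P$ in a hyperplane through $0$ which does not contain $P$.

There is at least one component of the first kind. Otherwise, near a point of $P\setminus\overline\Sigma$, the hypersurfaces $\widetilde M_j$ would converge to $P$, and this contradicts Lemma \ref{tube}. A component of the second kind would meet a component of the first kind, so there is none. Thus $P\nu\to0$ locally uniformly away from $P$.

Since $\mu_\infty(P)=0$, we can combine this with \eqref{tilt} to get $\int(1+H)|P\nu|^2\to0$. By Lemma \ref{sheet}, $P\nu\to0$ uniformly on $\widetilde M_j\cap\B_{10}$.

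Put $\eta=1/100$, and let $\eps$ be much smaller than $\eta$ and than the constants of Lemmas \ref{tube} and \ref{convex}. The conclusions above hold for every sufficiently fast sequence $k_j$. Hence we can fix one $j$ and rescale by $r_j^{-1}$ so that, for \emph{all} large $k$,
\begin{enumerate}
\item $M_k\in\G(\eps)$, and $|P\nu|\le\eps$ on $M_k\cap\B_{10}$;
\item $|\langle\nu,y\rangle|\le\eps|y|$ on $M_k\cap\B_{10}\cap\{|y|\ge\eps\}$;
\item $0\in Z$, and $Z\cap\B_{10}\subset\{|y|\le\eps\}$.
\end{enumerate}
From now on the scale is fixed. So $f$ is again a positive constant independent of $k$.

\emph{Step 3. One sheet.}
Along a subsequence there are points of $M_k$ tending to $0$ at which $H\to\infty$. Let $N_k$ be the component of $M_k\cap\{|x|<\frac12,\ |y|\le\frac12\}$ which contains this point. By (1) and (2), the map $x$ is a proper submersion on $N_k$ and on its boundary. So $N_k$ is a trivial bundle over the disc, with connected slices.

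If the slices were closed curves, (2) would confine them to $\{|y|\le\eps\}$, contrary to Lemma \ref{tube}. So they are embedded arcs which meet the circle $|y|=\frac12$ orthogonally, up to an error $C\eps$. By the Gauss--Bonnet formula, the total change of $\theta$ along such an arc is at most $\pi+C\eps$. By (1) and (2), the values of $\theta$ at the two ends vary by at most $C\eps$ with $x$. Pass to a subsequence and rotate the $y$-plane, so that $|\theta|\le C\eps$ at the final ends. Lemma \ref{convex} then gives
\begin{equation}\label{range}
-\pi-2\eta\le\theta\le2\eta\qquad\text{on }N_k .
\end{equation}

Let $Z_1\subset Z$ be the blow-up set of $N_k$. Pass to a further subsequence, such that the supremum of $H$ on $N_k$ in each rational ball has a limit in $[0,\infty]$. Then each point of $Z_1$ is a blow-up point of every subsequence. We have $0\in Z_1$, and $Z_1$ is an $(n-1,0)$ set by Theorem \ref{blow}.

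For each $Y\in Z_1$ there are points $X_k\in N_k$ with
\begin{equation}\label{points}
X_k\to Y,\qquad\theta(X_k)>-3\eta .
\end{equation}
Indeed, suppose not. Then along a subsequence $\theta$ would lie, near $Y$, in the interval $[-\pi-2\eta,-3\eta]$, whose length is less than $\pi$. The sheets of $N_k$ near $Y$ would be uniformly Lipschitz graphs over a fixed hyperplane, and Lemma \ref{lip} would bound their curvature.

\emph{Step 4. A Lipschitz face.}
Call the largest final subarc of a slice on which $\theta>-1$ its \emph{tail}. A tail is a graph over an interval of the $y_1$-axis which extends beyond $y_1=1/4$. Let $Z_0=Z_1\cap\{|x|\le1/100\}$, and let
\[
\D=\big\{(x,y_1):\ y_1<1/10,\ \ y_1-y_1(Y)>|x-x(Y)|\ \text{ for some }Y\in Z_0\big\}.
\]
We claim that the tails of $N_k$ cover any given compact subset of $\D$ when $k$ is large.

Given $(x,y_1)\in\D$, choose $Y\in Z_0$ and $s$ with $|x-x(Y)|<2s<y_1-y_1(Y)$. Take $X_k$ as in \eqref{points}. By Lemma \ref{convex} and \eqref{range}, $|\theta|\le4\eta$ on the slice through $X_k$, from $X_k$ on. Transport the arc of length $s$ starting at $X_k$ to the slice over $x$. The $y$-coordinates change by at most $4\eps s$. So the chord of the new arc makes an angle less than $1/2$ with the positive $y_1$-axis, and the endpoint of the new arc has $y_1$-coordinate less than $y_1(Y)+2s$.

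If $\theta\le-1/2$ on the whole new arc, the direction of its chord would lie in $[-\pi-2\eta,-1/2]$, which is not the case. Hence, by Lemma \ref{convex}, $\theta>-1/2-\eta$ from the endpoint on. The argument is locally uniform in $(x,y_1)$, and the claim follows.

Thus the tails form smooth graphs $y_2=u_k(x,y_1)$ over compact subsets of $\D$. These are admissible solutions with $|Du_k|\le2$. A subsequence converges locally uniformly in $\D$ to a function $u$. Two points of $\D\cap B_{1/50}$ can be joined in $\D$ by a path of length at most four times their distance. So $u$ is Lipschitz on $\D\cap B_{1/50}$, and we extend it from this set to a Lipschitz function on $\R^n$. The points $X_k$ in \eqref{points} lie on tails. Therefore $Z_0$ is contained in the graph of $u$.

Let $Z'$ be the projection of $Z_0$ to the $(x,y_1)$-space. It contains $0$ and lies in $\{|y_1|\le\eps\}$. A point of $Z'$ nearest to $(0,-1/100)$ is therefore within $C\sqrt\eps$ of $0$, and the corresponding direction $\xi$ is within $C\sqrt\eps$ of the positive $y_1$-axis. Condition (1) of Lemma \ref{face} holds because $Z_1$ is an $(n-1,0)$ set. Condition (2) holds by the definition of $\D$. This contradiction proves the theorem.
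\end{proof}

\section{Proof of Theorem \ref{plateau}}

We use the following case of the existence theorem of Ivochkina--Lin--Trudinger \cite{ILT}. Let $D$ be a bounded smooth domain in $\R^N$, $N\ge3$, whose boundary satisfies $H>0$ and $\sigma_2>f$. Suppose that equation \eqref{eq} for graphs over $D$ has a bounded admissible viscosity subsolution. Then the Dirichlet problem has a smooth admissible solution for all smooth boundary values.

\begin{proof}
We consider graphs of dimension $n+1\le6$ over $D$. Choose $\phi\in C^\infty(\overline D)$ with $\pm\phi>0$ on $S^\pm$, and let $d$ be the distance to $\partial D$.

\emph{Step 1. Barriers.}
At any $x\in D$, the function $d$ is touched from above by $\tilde d=d(\,\cdot-se)+s$. Here $e$ is the inner normal at a nearest boundary point, and $s<d(x)$ is close to $d(x)$. The function $\tilde d$ is smooth near $x$, and its derivatives at $x$ are as close as we like to those of $d$ at that boundary point. So, for a fixed large $K$, the level set of $\phi-K\tilde d$ through $x$ has $H>0$ and $\sigma_2>f$, with a margin independent of $x$.

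As $\Lambda\to\infty$, the principal curvatures of the graph of $\Lambda(\phi-K\tilde d)$ tend uniformly to those of this level set, together with $0$. Hence, for large $\Lambda$, the function $\Lambda(\phi-Kd)$ is touched from below at every point by a smooth strict admissible subsolution. In the same way, $\Lambda(\phi+Kd)$ is touched from above at every point by a smooth function of negative mean curvature.

It follows that there is an admissible solution $u_\Lambda$ with boundary values $\Lambda\phi$. By the maximum principle,
\begin{equation}\label{barrier}
|u_\Lambda-\Lambda\phi|\le K\Lambda d\qquad\text{in }D .
\end{equation}

\emph{Step 2. A vertical limit.}
Take $\Lambda=k^3$. Divide $[0,k^2]$ into $k$ intervals of length $k$. For the midpoint $z_k$ of one of them,
\begin{equation}\label{thin}
\big|\{x\in D:\ |u_\Lambda(x)-z_k|<k/2\}\big|\le|D|/k .
\end{equation}
Let $M_k$ be the graph of $u_\Lambda-z_k$. By Theorem \ref{main} and Lemma \ref{mass}, the curvature and the area of $M_k$ are locally uniformly bounded in $D\times\R$. The equation $\sigma_2^{1/2}=f^{1/2}$ is then concave and uniformly elliptic for the local graphs over tangent planes. By the Evans--Krylov and Schauder estimates \cite{GT}, a subsequence converges smoothly.

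We show that two different sheets cannot converge to sheets through the same point. Otherwise two consecutive sheets would do so, and their limits would be tangent at that point. If the epigraph lies between them, this contradicts $H\ge\sqrt{2f}$ at the point of contact. If the subgraph lies between them, apply \eqref{outward} to the region between the two sheets in a ball of small radius $\rho$. In the limit the left side is at least $c\rho^{n+1}$ and the right side is at most $C\rho^{n+2}$, again a contradiction.

So the limit is a properly embedded solution of multiplicity one, and it bounds the limit of the epigraphs. By \eqref{thin}, the integral of the vertical component of $\nu$ over compact subsets of $M_k$ tends to $0$. Hence the limit is a cylinder $M\times\R$, which bounds a region $\Omega\times\R$.

\emph{Step 3. Properties of $M$.}
The hypersurface $M\subset D$ is smooth and properly embedded, and it satisfies \eqref{eq}. Since $z_k/\Lambda\to0$, \eqref{barrier} shows that $\Omega$ contains $\{\phi<-Kd\}$ and is disjoint from $\{\phi>Kd\}$, and that $M\subset\{|\phi|\le Kd\}$. Thus $M$ separates $S^+$ from $S^-$, and $\overline M\cap\partial D\subset\Gamma$. Every point of $\Gamma$ is a limit of points of both $S^+$ and $S^-$, so it lies in $\overline M$.

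Applying \eqref{outward} to $M_k$ in $D\times(-l,l)$ and passing to the limit gives $2l|M|\le2l|\partial D|+2|D|$. Hence $|M|\le|\partial D|$. Finally, $M\times\R$ is stable, being a smooth limit of graphs. Using test functions $\psi(x)\chi(z/l)$ and letting $l\to\infty$, we see that $M$ is stable.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{kato}}

\begin{proof}
Differentiating \eqref{eq} twice and commuting derivatives, as in \cite{Q}, gives
\[
LH+VH=|\nabla A|^2-|\nabla H|^2+2f|A|^2 .
\]
This implies \eqref{jacobi}.

To prove \eqref{k1}, we work at a point in a principal frame, and we scale so that $H=1$ there. Fix $i$, and put $a_j=h_{jji}$, $t=T^{ii}=1-\lambda_i$ and
\[
q_i=a_i^2+3\sum_{j\ne i}a_j^2 .
\]
By the Codazzi equation, $Q\ge\sum_i(q_i-H_i^2)$. We have
\[
\sum_{j\ne i}\lambda_j=t,\qquad\sum_{j\ne i}\lambda_j^2\le t(2-t),
\]
and consequently $0<t\le2(n-1)/n$.

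Differentiating $H=\tr A$ and $H^2=|A|^2+2f$ gives $H_i=\sum a_j=\sum\lambda_ja_j$. So $H_i=\sum(s\lambda_j+1-s)a_j$ for every $s\in\R$. By the Cauchy--Schwarz inequality,
\begin{align*}
H_i^2&\le q_i\Big[(1-st)^2+\frac13\sum_{j\ne i}(s\lambda_j+1-s)^2\Big]\\
&\le q_i\Big[1-\frac{4ts-2t^2s^2-(n-1)(1-s)^2}{3}\Big].
\end{align*}
Choose $s=(2t+n-1)/(2t^2+n-1)$. The last bracket becomes $G/(G+tF)$, where
\[
F=4(n-1)-2(n-3)t,\qquad G=2nt^2-4(n-1)t+3(n-1)>0 .
\]
Therefore $q_i-H_i^2\ge(F/G)\,tH_i^2$.

The function $F-\frac4nG$ is concave in $t$. It is nonnegative at $t=0$ and vanishes at $t=2(n-1)/n$. This proves the first inequality in \eqref{k1}. Moreover,
\[
F-\frac43G=\frac{2t}3(5n+1-4nt)\ge0\qquad\text{for }t\le\frac54 .
\]
If $m\le H/4$, then $t\le5/4$ for every $i$. This proves the second inequality.

Finally, $U=(A,\sqrt{2f})/H$ is a unit vector, so $|\nabla A|^2=|\nabla H|^2+H^2|\nabla U|^2$. That is, $Q=H|\nabla U|^2$. The number $m/H$ is the distance from $U$ to the cone $\{(v\otimes v,0)\}$, which is invariant under parallel transport. Hence $|\nabla(m/H)|\le|\nabla U|$, and \eqref{k2} follows.
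\end{proof}

\subsection{The iteration in the proof of Theorem \ref{local}}

\begin{proof}
Put $\alpha=1/(n-1)$. Let $\psi_1,\psi_2\ge0$ be compactly supported Lipschitz functions. Apply Lemma \ref{sob} to $S=\psi_1T+s\psi_2I$, whose determinant is at least $(\psi_1H/4)^{n-1}s\psi_2$. Optimizing in $s>0$, we obtain
\begin{equation}\label{mixed}
\int H\psi_1\psi_2^\alpha\le C\Big(\int|T\nabla\psi_1|+\psi_1\Big)\Big(\int|\nabla\psi_2|+H\psi_2\Big)^\alpha .
\end{equation}

Define
\[
a_0=\frac72,\qquad a_{i+1}=(1+2\alpha)a_i-\frac{2(n-2)}n .
\]
The fixed point of this recursion is $(n-1)(n-2)/n\le10/3$. Hence $a_i$ increases, and
\[
\tfrac16(1+2\alpha)^i\le a_i\le\tfrac72(1+2\alpha)^i .
\]
Let $D_i=\{\phi>(1-2^{-i-1})\delta\}$ and $I_i=\int_{D_i}m^2H^{a_i+1}$. By \eqref{start}, $I_0\le C$.

Fix $i$, and write $a=a_i$ and $a'=a_{i+1}$. The symbol $\lesssim$ allows a factor $C^{i+1}$, with $C=C(n,f,K,\delta)$. Choose three cutoffs $\eta,\eta_1,\eta_2$, which are functions of $\phi$ supported in $\overline{D_i}$, with gradients $\lesssim1$. We require that $\eta=1$ on $D_{i+1}$, that $\eta_1=1$ on the support of $\eta$, and that $\eta_2=1$ on the support of $\eta_1$.

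Testing \eqref{jacobi} with $\eta_2^2H^a$, and using $m\ge\sqrt{2f}$, gives
\begin{equation}\label{energy}
\int\eta_2^2H^a(Q+H)\lesssim I_i .
\end{equation}
By \eqref{ell}, \eqref{k1} and \eqref{k2},
\begin{equation}\label{grads}
|T\nabla b|+m|\nabla b|+H|\nabla(m/H)|\le C\sqrt{HQ}.
\end{equation}

Take $\psi_2=\eta_1^2m^2H^a=\eta_1^2(m/H)^2H^{a+2}$. By \eqref{grads},
\[
|\nabla\psi_2|+H\psi_2\lesssim\eta_2^2H^a(Q+m^2H).
\]
Thus \eqref{mixed} and \eqref{energy} give, for $\psi_1$ supported in $\{\eta_1=1\}$,
\begin{equation}\label{hardy}
\int\psi_1m^{2\alpha}H^{1+\alpha a}\lesssim I_i^\alpha\int\big(|T\nabla\psi_1|+\psi_1\big).
\end{equation}
We use this inequality twice.

First let $\psi_1=\eta^2H^{(1+\alpha)a}$. By \eqref{grads},
\[
|T\nabla\psi_1|+\psi_1\lesssim\eta H^{(1+\alpha)a+1/2}(Q+H)^{1/2}.
\]
By \eqref{hardy}, the Cauchy--Schwarz inequality, \eqref{energy} and $m\ge\sqrt{2f}$,
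\[
J_1:=\int\eta^2m^{2\alpha}H^{1+(1+2\alpha)a}\lesssim I_i^{\alpha+1/2}J_1^{1/2}.
\]
Hence $J_1\lesssim I_i^{1+2\alpha}$.

Next let $s=(a+a')/2$ and $\psi_1=\eta^2(m/H)^2H^{s+1}$. By \eqref{grads},
\[
|T\nabla\psi_1|+\psi_1\lesssim\eta\,mH^{s+1/2}(Q+H)^{1/2}.
\]
With $J=\int\eta^2m^2H^{a'+1}$ we find in the same way that
\[
J_2:=\int\eta^2m^{2+2\alpha}H^{s+\alpha a}\lesssim I_i^{\alpha+1/2}J^{1/2}.
\]

The exponent $a'$ was chosen so that
\[
\alpha\big(1+(1+2\alpha)a\big)+(1-\alpha)(s+\alpha a)=a'+1 .
\]
Also $2\alpha^2+(1-\alpha)(2+2\alpha)=2$. So H\"older's inequality gives $J\le J_1^\alpha J_2^{1-\alpha}$. Inserting the bounds for $J_1$ and $J_2$, we conclude that
\[
I_{i+1}\le J\le C^{i+1}I_i^{1+2\alpha}.
\]
It follows that $I_i\le C^{(1+2\alpha)^i}\le C^{6a_i}$. Taking $a_i$-th roots and letting $i\to\infty$, we obtain $H\le C$ on $\{\phi>\delta\}$.
\end{proof}

\begin{thebibliography}{99}

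\bibitem{Be} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. 240 (2025).

\bibitem{Cr} F. F. Cruz, \emph{Radial graphs of constant curvature and prescribed boundary}, arXiv:1508.06881.

\bibitem{E} M. Eichmair, \emph{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. 83 (2009).

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{FS} Z. Fan and R. Shankar, \emph{Interior estimates and regularity for the scalar curvature equation in dimension 4}, arXiv:2608.22748.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GS} B. Guan and J. Spruck, \emph{The existence of hypersurfaces of constant Gauss curvature with prescribed boundary}, J. Differential Geom. 62 (2002).

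\bibitem{GQ} P. Guan and G. Qiu, \emph{Interior $C^2$ regularity of convex solutions to prescribing scalar curvature equations}, Duke Math. J. 168 (2019).

\bibitem{H52} E. Heinz, \emph{\"Uber die L\"osungen der Minimalfl\"achengleichung}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. (1952).

\bibitem{H59} E. Heinz, \emph{On elliptic Monge--Amp\`ere equations and Weyl's embedding problem}, J. Analyse Math. 7 (1959).

\bibitem{ILT} N. Ivochkina, M. Lin and N. S. Trudinger, \emph{The Dirichlet problem for the prescribed curvature quotient equations with general boundary values}, in: Geometric analysis and the calculus of variations, International Press, 1996, 125--141.

\bibitem{K} N. J. Korevaar, \emph{A priori interior gradient bounds for solutions to elliptic Weingarten equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987).

\bibitem{L} F. Labourie, \emph{Immersions isom\'etriques elliptiques et courbes pseudo-holomorphes}, J. Differential Geom. 30 (1989).

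\bibitem{LW} Z. Li and K. Wu, \emph{Interior Hessian estimates for the quadratic Hessian equation}, arXiv:2608.23233.

\bibitem{Mo} C. Mooney, \emph{Remarks on the quadratic Hessian equation}, arXiv:2505.14586.

\bibitem{Q} G. Qiu, \emph{Interior curvature estimates for hypersurfaces of prescribing scalar curvature in dimension three}, Amer. J. Math. 146 (2024).

\bibitem{QY} G. Qiu and J. Yan, \emph{Interior curvature estimates for the graphical scalar curvature equation in all dimensions}, arXiv:2609.02581.

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{SSY} R. Schoen, L. Simon and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. 134 (1975).

\bibitem{ScY} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. 79 (1981).

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

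\bibitem{SY} R. Shankar and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. 201 (2025).

\bibitem{SUW} W. Sheng, J. Urbas and X.-J. Wang, \emph{Interior curvature bounds for a class of curvature equations}, Duke Math. J. 123 (2004).

\bibitem{Si} L. Simon, \emph{Remarks on curvature estimates for minimal hypersurfaces}, Duke Math. J. 43 (1976).

\bibitem{Sm} G. Smith, \emph{The Plateau problem for convex curvature functions}, arXiv:1008.3545.

\bibitem{TW} N. S. Trudinger and X.-J. Wang, \emph{On locally convex hypersurfaces with boundary}, J. Reine Angew. Math. 551 (2002).

\bibitem{WY} M. Warren and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{W} B. White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. 102 (2016).

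\end{thebibliography}

\end{document}
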